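\documentclass[leqno,12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{Main}{Theorem}
\renewcommand{\theMain}{\Alph{Main}}
\newtheorem{Theorem}{Theorem}[subsection]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\Chow}{\operatorname{Chow}}

\begin{document}

\title[The number of algebraic cycles of given degree]
{An asymptotic formula for the number of algebraic cycles of given degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For an arbitrary polarized projective scheme over $\FF_q$, we give an asymptotic formula, and a complete asymptotic expansion, for the number of effective cycles of fixed dimension and large degree. The main term is a periodic constant times $q$ raised to a quasi-polynomial. We also count integral subvarieties, and we show that, over any algebraically closed field, the dimension of the Chow variety is eventually a quasi-polynomial in the degree.
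\end{abstract}

\maketitle

\section*{Introduction}

Fix a projective scheme $X$ over $\FF_q$, an ample line bundle $H$, and an integer $l$ with $1\le l<\dim X$. Write $n_k(X)$ for the number of effective $l$-cycles on $X$ of $H$-degree $k$. Moriwaki \cite[Theorem A]{Mo} proved that
\[
0<\limsup_{k\to\infty}\frac{\log_q n_k(X)}{k^{l+1}}<\infty ,
\]
with an upper bound independent of $q$. Our purpose is to determine $n_k(X)$ itself, up to an exponentially small relative error and with no hypothesis on $X$. (In the excluded cases $l=0$ and $l=\dim X$, the series $\sum n_k(X)T^k$ is a rational function.)

Let $\YY_e$ be the finite set of normalizations $Y\to X$ of the $(l+1)$-dimensional subvarieties of $X$ of degree $e$, and let $\delta$ be the least $e$ with $\YY_e\ne\emptyset$. For $Y\in\YY_e$ and a Weil divisor class $\alpha\in\Cl(Y)$, put
\[
q_Y=\#H^0(Y,\OO_Y),\qquad \chi(\alpha)=\chi(Y,\OO_Y(\alpha)),\qquad
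P_\alpha(m)=\chi(\alpha+mH)-\chi(\alpha).
\]
Thus $P_\alpha$ is a polynomial with leading term $em^{l+1}/(l+1)!$. Polynomials are ordered by their values at large arguments. We say that $(X,H)$ has \emph{complexity at most $\kappa$} if there are $a,N\le\kappa$ and an embedding $X\subset\PP^N$ with $\OO_X(1)=H^{\otimes a}$ whose image is set-theoretically defined by forms of degree at most $\kappa$.

\begin{Main}[Effective cycles]\label{thm:A}
Let $r\ge0$ satisfy $n_r(X)>0$. Call a pair $(Y,\alpha)$, with $Y\in\YY_\delta$ and $\alpha\in\Cl(Y)$, \emph{admissible} if $n_{r-\deg\alpha}(X)>0$.
\begin{enumerate}
\item Among the polynomials $P_\alpha$ of admissible pairs there is a largest one, $P$. As $m\to\infty$,
\[
n_{r+m\delta}(X)=\theta_0\,q^{P(m)}\bigl(1+O(q^{-m})\bigr),
\]
where
\[
\theta_0=\sum_{\substack{(Y,\alpha)\ \mathrm{admissible}\\ P_\alpha=P}}
n_{r-\deg\alpha}(X)\,\frac{q^{\chi(\alpha)}}{q_Y-1}>0 .
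\]
This sum converges, and it has finitely many terms if $l\ge2$.
\item There are real numbers $\theta_1,\theta_2,\ldots$ such that, for every $M\ge1$,
\[
\Bigl|\,n_{r+m\delta}(X)\,q^{-P(m)}-\sum_{i=0}^{M-1}\theta_iq^{-im}\Bigr|\le q^{C-Mm}
\qquad(m\ge C).
\]
Here $C$ depends only on $M$, $r$, $P$ and the complexity of $(X,H)$. If $r=0$, it depends only on $M$ and the complexity, and $q^{-C}\le\theta_0\le q^C$.
\end{enumerate}
\end{Main}

At most $\delta$ values of $r$ suffice to cover all $k$ with $n_k(X)\ne0$. The error term in (1) cannot be improved in general. Singular $Y$ and non-Cartier classes may contribute to $\theta_0$ even when $X$ is smooth. Both points are illustrated in Section~\ref{sub:remarks}.

Next let $p_k(X)$ be the number of $l$-dimensional subvarieties of degree $k$. Here even the leading coefficient of the exponent may oscillate. Put
\[
\delta(k)=\inf\{e\mid\text{some $Y\in\YY_e$ has a divisor class of degree $k$}\}.
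\]

\begin{Main}[Subvarieties]\label{thm:B}
The function $\delta(k)$ is periodic. Let $T$ be a period divisible by all its finite values, and let $r\ge 0$.
\begin{enumerate}
\item If $\delta(r)=\infty$, then $p_k(X)=0$ for all large $k\equiv r\pmod T$.
\item If $\delta(r)=e<\infty$, there is a largest polynomial $Q$ among the $P_\alpha$ with $Y\in\YY_e$ and $\deg\alpha=r$. As $m\to\infty$ through multiples of $T/e$,
\[
p_{r+me}(X)=\Biggl(\sum_{Y\in\YY_e}\ \sum_{\deg\alpha=r,\ P_\alpha=Q}
\frac{q^{\chi(\alpha)}}{q_Y-1}\Biggr)q^{Q(m)}\bigl(1+O(q^{-m})\bigr).
\]
\end{enumerate}
\end{Main}

Since our estimates are uniform in $q$, they also have a geometric consequence.

\begin{Main}[Chow varieties]\label{thm:C}
Let $(X,H)$ be a polarized projective scheme over any algebraically closed field, let $1\le l<\dim X$, and let $\delta$ be the least degree of an $(l+1)$-dimensional subvariety. If the Chow variety $\Chow_{l,r}(X)$ of effective $l$-cycles of degree $r$ is non-empty, then $\dim\Chow_{l,r+m\delta}(X)$ agrees for large $m$ with a polynomial in $m$ whose leading term is $\delta m^{l+1}/(l+1)!$.
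\end{Main}

Apart from \cite{Mo}, the closest earlier work is the following. Wan \cite{Wan} and Haessig \cite{Ha} studied $\sum n_k(X)T^k$ as a $p$-adic function, in particular for divisors. Holschbach \cite{Ho} proved density theorems for prime divisors. Cesaratto, von zur Gathen and Matera \cite{CGM} estimated the number of curves in $\PP^N$, with bounds aimed at the case where $q$ is large compared with the degree. The dimension of $\Chow_{l,k}(\PP^N)$ was computed by Eisenbud and Harris \cite{EH} for $l=1$; see Lehmann \cite{Le} for all $l$, and for the order of growth of this dimension on other varieties. The principle that the largest families of $l$-cycles are families of divisors comes from these last two papers.

The proof has two main steps. An interpolation argument, in the spirit of Chardin--Philippon \cite{CP} and Walsh \cite{Wa}, reduces the problem to divisors on the members of $\YY_\delta$. We then prove a bound for $h^0(\alpha)$ which is exact in its first two terms, and which decreases quadratically as $\alpha$ moves away from the ray of $H$. Bounds of this general kind go back to Koll\'ar and Matsusaka \cite{KM}. The quadratic term is what allows us to sum over the class group. We do not treat the Arakelov analogue \cite[Theorem B]{Mo}.

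\section{Notations and Conventions}

\subsection{}
A subvariety is an integral closed subscheme; it need not be geometrically integral. Degrees are taken with respect to $H$. Degrees and dimensions of cohomology groups are computed over the ground field. We have $n_0=1$, and we put $n_k=0$ for $k<0$. Throughout,
\[
d=l+1,\qquad \sigma_e=\frac1{d!\,e^{\,l}} .
\]

\subsection{}\label{sub:const}
Fix an embedding $X\subset\PP^N$ as in the definition of complexity at most $\kappa$. The letters $C$ and $c$ denote positive constants which may change from line to line. They depend only on $\kappa$ and on the parameters indicated, and never on $q$. \emph{Bounded} means bounded by such a constant.

By \cite[Theorem A]{Mo}, or simply by counting Chow forms, a projective space of bounded dimension has at most $q^C$ effective cycles of bounded degree. By B\'ezout's inequality, the components of $X_{\rm red}$ are bounded in number and degree. Cutting one of them successively by coordinate hyperplanes, we see that $\delta$ is bounded.

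\subsection{}\label{sub:family}
Over all algebraically closed fields, the subvarieties of bounded degree in a projective space of bounded dimension have finitely many Hilbert polynomials \cite{Kl}. Hence they are geometric fibers of one family over a scheme of finite type over $\ZZ$. The same holds for their normalizations and, in dimension two, for suitable resolutions, together with finitely many chosen divisors. Indeed, one makes the construction at a geometric generic point of the base, spreads it over a finite cover of an open set, and applies Noetherian induction. We use the following consequences.

(a) If $e$ is bounded and $Y\in\YY_e$, then there is a bounded $b$ such that $bH$ is very ample on $Y$ and $h^0(Y,bH)$ is bounded. The prime divisors of $Y$ at whose generic points $Y$ is not isomorphic to its image in $X$ have bounded degree.

(b) Let $S$ be a normal surface of bounded degree in a projective space of bounded dimension, with hyperplane class $A$. Then $H^i(S,tA)=0$ for $i>0$ and $t\ge C$. There are a resolution $\pi:S'\to S$ and an effective divisor $G\sim u\pi^*A-K_{S'}$ for which the following are bounded: $u$, $b_2(S')$, $|\chi(\OO_{S'})|$, the number of exceptional curves, and all intersection numbers among $\pi^*A$, $K_{S'}$, the exceptional curves and the components of $G$.

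\subsection{}\label{sub:type}
Fix $M\ge1$. Let $P$ be an integer-valued polynomial of degree at most $d$, with bounded coefficients and $P(0)=0$. A sequence $(u_m)$ is \emph{of type $(P,\theta)$} if there are real numbers $\theta_0=\theta,\theta_1,\dots,\theta_{M-1}$, of absolute value at most $q^C$, such that
\[
\Bigl|u_mq^{-P(m)}-\sum_{i<M}\theta_iq^{-im}\Bigr|\le q^{C-Mm}\qquad(m\ge C).
\]
This notion is compatible with linear combinations of at most $q^C$ sequences with coefficients of absolute value at most $q^C$.

If $Q<P$ is another such polynomial, then $q^{Q(m)}$ is of type $(P,0)$. For either $P-Q=im$ with an integer $i\ge1$, or $P-Q$ has degree at least two and leading coefficient at least $1/d!$.

\section{Preliminaries}

\subsection{The largest component of a cycle}
The next lemma lets us pass between effective cycles and subvarieties.

\begin{Lemma}\label{lem:monoid}
Write $n_k$ and $p_k$ for the counting functions of a polarized projective scheme over $\FF_q$. Assume that $p_k\le q^{\sigma k^d+Bk^l}$ for all $k\ge1$, where $\sigma>0$ and $B\ge0$. Define $\mu_j$ by $\sum\mu_jz^j=(\sum n_jz^j)^{-1}$. If $J\ge1$ and $k$ is large in terms of $J,\sigma,B,l$, then both
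\[
\Bigl|n_k-\sum_{0\le j<J}n_jp_{k-j}\Bigr|\quad\text{and}\quad
\Bigl|p_k-\sum_{0\le j<J}\mu_jn_{k-j}\Bigr|
\]
are at most $q^{\sigma k^d-(\sigma J-B-2)k^l}$. Moreover $|\mu_j|\le n_j\le q^{\sigma j^d+(B+1)j^l}$.
\end{Lemma}

\begin{proof}
There are at most $2^k$ partitions $k=\sum k_i$. Each satisfies $\sum k_i^l\le k^l$ and $\sum k_i^d\le k^l\max k_i$. This gives the bound for $n_j$, and $|\mu_j|\le n_j$ follows from $\sum\mu_jz^j=\prod(1-z^k)^{p_k}$. It also shows that at most
\[
\eta(k)=q^{\sigma(k-J)k^l+(B+1)k^l}
\]
cycles of degree $k$ have all their components of degree at most $k-J$. For $k\ge2J$, any other cycle is uniquely the sum of a subvariety of degree $k-j$ and an effective cycle of degree $j<J$. So the first difference is at most $\eta(k)$.

For $k\ge3J$, insert this estimate into $\sum_{j<J}\mu_jn_{k-j}$. In the resulting sum $\sum_{i,j<J}\mu_jn_ip_{k-i-j}$, the terms with $i+j<J$ add up to $p_k$, and the others have $p_{k-i-j}\le\eta(k)$. Hence the second difference is at most
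\[
\Bigl(\sum_{j<J}|\mu_j|\Bigr)\Bigl(1+\sum_{i<J}n_i\Bigr)\eta(k),
\]
which is at most $q^{k^l}\eta(k)$ for large $k$.
\end{proof}

\subsection{Weil divisors on a normal surface}
Let $S$, $A$, $\pi$ and $G$ be as in \ref{sub:family}(b). We use Mumford's rational pull-back $\pi^*$ and intersection product for Weil divisors \cite{Mu1}. By the Hodge index theorem,
\[
\|E\|^2=\frac{(E\cdot A)^2}{(A^2)}-(E^2)
\]
defines a Euclidean seminorm, with $\|E+A\|=\|E\|$. The numbers $|K_S\cdot A|$ and $\|K_S\|$ are bounded.

\begin{Lemma}\label{lem:surface}
The following hold with $C$ independent of $R\ge1$.
\begin{enumerate}
\item At most $CR^C$ numerical classes of Weil divisors $E$ have a given value of $E\cdot A$ and $\|E\|\le R$.
\item If $E$ is effective, then $\|E\|\le C\,(E\cdot A)$.
\item If $|E\cdot A|\le R$ and $\|E\|\le R$, then $\chi(S,E)\ge-CR^2$, and
\[
H^1(S,E+tA)=H^2(S,E+tA)=H^1(S,E-tA)=0\qquad(t\ge CR).
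\]
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) The denominators of $\pi^*E$ divide the determinant of the intersection matrix of the exceptional curves, which is bounded. So distinct classes of equal degree are at distance at least $c$ in a Euclidean space of dimension less than $b_2(S')$. Comparing volumes gives the assertion.

(2) By the triangle inequality we may assume that $E$ is prime. Its strict transform $E'$ satisfies $(E^2)\ge(E'^2)$. If $E'$ is a component of $G$, then $(E'^2)\ge-C$. Otherwise, adjunction gives $(E'^2)\ge-2-K_{S'}\cdot E'\ge-2-u(E\cdot A)$.

(3) We have $\pi_*\OO_{S'}(\lfloor\pi^*E\rfloor)=\OO_S(E)$, and $\pi^*E-\lfloor\pi^*E\rfloor$ is exceptional with coefficients in $[0,1)$. The Leray spectral sequence and Riemann--Roch on $S'$ yield
\[
\chi(S,E)\ge\chi(S',\lfloor\pi^*E\rfloor)\ge\tfrac12E\cdot(E-K_S)-C\ge-CR^2 .
\]
Reflexive sheaves on $S$ are Cohen--Macaulay, so $H^i(S,E)$ is dual to $H^{2-i}(S,K_S-E)$. In particular $H^2(S,\pm E+tA)=0$ for $t\ge CR$. Applying the first two inequalities above to $t_0A-E$, we find an integer $0\le t_0\le CR$ such that $t_0A-E\sim\Gamma$ with $\Gamma$ effective.

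Write $\Gamma=\sum\Gamma_i$ as a sum of prime divisors, with repetitions allowed. Let $k_i=\Gamma_i\cdot A$ and $k=\sum k_i\le CR$. By Gruson--Lazarsfeld--Peskine \cite{GLP}, the ideal sheaf $I_i$ of $\Gamma_i$ in the ambient projective space is $k_i$-regular. So it has a presentation with generators of degree $k_i$ and linear relations. Consequently $\mathcal G=\OO_S\otimes\bigotimes_iI_i$ has a presentation
\[
\OO_S(-k-1)^{\oplus v}\longrightarrow\OO_S(-k)^{\oplus w}\longrightarrow\mathcal G\longrightarrow0 .
\]
As $H^2(S,-)$ is right exact, $H^1(\mathcal G(t))=0$ for $t\ge k+C$. The natural map $\mathcal G\to\OO_S(-\Gamma)$ has kernel supported on $\Gamma$ and cokernel of finite length. It is therefore surjective on $H^1$ after any twist. This proves $H^1(S,E+tA)=0$ for $t\ge CR$. The last vanishing follows by duality from the same statement for $K_S-E$.
\end{proof}

\section{The number of divisors}\label{sec:div}

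In this section $Y\in\YY_e$, and all constants may depend on $e$.

\subsection{Estimates of linear systems}
Let $A=bH$ be as in \ref{sub:family}(a). Replacing $\FF_q$ by $\FF_{q_Y}$ divides all degrees and dimensions by the same integer, which is at most $e$. This does not affect the two lemmas below, so in this subsection we assume that $Y$ is geometrically integral.

Take an uncountable algebraically closed field $\Omega\supset\FF_q$, and successive very general hyperplane sections
\[
Y_\Omega=Y_d\supset\cdots\supset Y_2=S\supset Y_1
\]
with respect to $A$. The $Y_i$ are normal and integral. Since $\Cl(Y)$ is countable, we may assume that $F_i=\OO_Y(\alpha)|_{Y_i}$ is reflexive of rank one for all $\alpha\in\Cl(Y)$ and all $i$; see \cite[Corollaries 1.1.14 and 1.1.15]{HL}. (Langer \cite{La2} uses the same device to intersect Weil divisors.) There are exact sequences
\begin{equation}\label{eq:seq}
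0\longrightarrow F_i(-1)\longrightarrow F_i\longrightarrow F_{i-1}\longrightarrow0 .
\end{equation}
The restriction $\Cl(Y)\to\Cl(S)$ is a homomorphism. Put $\|\alpha\|=\|\alpha|_S\|$, so that $\|\alpha+H\|=\|\alpha\|$.

Let $s_0$ be the largest integer with $h^0(F_2(-s_0))\ne0$. By \eqref{eq:seq} we have $h^0(F_i(-j))\le\sum_{s\ge j}h^0(F_{i-1}(-s))$, and for $i=2$ the sum may be stopped at $s_0$. Hence
\begin{equation}\label{eq:sum}
h^0(\alpha)\le\sum_{0\le s\le s_0}\binom{s+l-1}{l-1}h^0(F_1(-s)).
\end{equation}
In particular $h^0(\alpha)$ is bounded when $\deg\alpha$ is. The same argument applies to any Weil divisor on $S$.

\begin{Lemma}\label{lem:upper}
There is a polynomial $\Phi$, with bounded coefficients and leading term $\sigma_ek^d$, having the following properties.
\begin{enumerate}
\item For every $\alpha$, the polynomial $\chi(\alpha+mH)-\Phi(\deg\alpha+me)$ in $m$ has degree at most $l-1$.
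\item If $\alpha$ is effective of degree $k\ge1$, then $\|\alpha\|\le Ck$ and
\[
h^0(\alpha)\le\Phi(k)+\bigl(C-c\|\alpha\|^2\bigr)k^{l-1}.
\]
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $g$ be the genus of $Y_1$. Put $\Delta=(A^d)$ and $x=\deg\alpha/(be)$, so that $\deg F_1(t)=\Delta(x+t)$. Define
\[
\Psi(x)=\Delta\binom{x+l}{l+1}+(1-g)\binom{x+l}{l},\qquad\Phi(k)=\Psi\bigl(k/(be)\bigr).
\]
As functions of $t$, both $\chi(F_d(t))$ and $\Psi(x+t)$ have $l$-th backward difference $\Delta(x+t)+1-g$. This proves (1).

Let $\alpha$ be effective of degree $k\ge 1$. Then $s_0\ge0$, and Lemma~\ref{lem:surface}(2) shows that $\rho=x-s_0$ satisfies
\[
c\|\alpha\|\le\rho\le x.
\]
For $0\le s\le x$ we have $h^1(F_1(-s))\le g$, and this number vanishes for all but boundedly many such $s$. With $v=\lfloor x\rfloor$, Riemann--Roch therefore gives
\begin{multline*}
\sum_{0\le s\le x}\binom{s+l-1}{l-1}h^0(F_1(-s))\\
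\le\Delta\binom{v+l}{l+1}+\bigl(\Delta(x-v)+1-g\bigr)\binom{v+l}{l}+Ck^{l-1}
\le\Psi(x)+Ck^{l-1}.
\end{multline*}
If $\rho\le8(g+1)$, then $\|\alpha\|$ is bounded, and we are done by \eqref{eq:sum}. Otherwise there are at least $\rho/8$ integers $s$ with $\rho/4\le x-s\le\rho/2$. Each of them satisfies $s>s_0$, $s\ge x/2$ and $h^0(F_1(-s))\ge\rho/8$. They contribute at least $c\rho^2k^{l-1}$ to the last sum, and they do not occur in \eqref{eq:sum}. This proves (2).
\end{proof}

The first part of the next lemma is a rank one case of the boundedness theorems for sheaves; compare \cite{La1}. We include a direct proof.

\begin{Lemma}\label{lem:bounded}
\begin{enumerate}
\item Suppose that $|\deg\alpha|\le R$ and $\|\alpha\|\le R$. Then, with constants depending on $R$, there are at most $q^C$ possibilities for $\alpha$, the polynomial $\chi(\alpha+mH)$ has bounded coefficients, and it equals $h^0(\alpha+mH)$ for $m\ge C$.
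\item With $C$ independent of $R$ and of the degree, at most $q^C(1+R)^C$ classes of a given degree satisfy $\|\alpha\|\le R$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) By Lemma~\ref{lem:surface}(3) there is a bounded $t_0$ such that $F_2$ is $t_0$-regular and $h^1(F_2(t))=0$ for $|t|\ge t_0$. For $|t|\le t_0$, the numbers $h^0(F_2(t))$ and, by duality, $h^2(F_2(t))$ are bounded, while $\chi(F_2(t))\ge-C$. So $h^1(F_2(t))$ is bounded.

Let $i\ge3$. Since $F_i$ has depth at least two at closed points, $H^1(F_i(t))=0$ for $t\ll0$. By \eqref{eq:seq},
\[
h^1(F_i(t))\le\sum_{s\le t}h^1(F_{i-1}(s)).
\]
Inductively, $h^1(F_i(t))$ vanishes for $t\le-t_0$ and is bounded when $t$ is bounded. Now recall Mumford's argument \cite[Lecture 14]{Mu2}: if $F_{i-1}$ is $v$-regular, then $F_i$ is $\bigl(v+h^1(F_i(v-1))\bigr)$-regular. It follows that $F_d$ is $v$-regular for a bounded $v$.

Thus $\alpha+vA$ is effective of bounded degree, which leaves at most $q^C$ possibilities for $\alpha$. Applying the regularity bound to $\alpha+jH$ for $0\le j<b$, we get $h^0(\alpha+mH)=\chi(\alpha+mH)$ for $m\ge C$. This polynomial then has bounded values at $d+1$ consecutive bounded integers, so its coefficients are bounded.

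(2) By (1), the homomorphism from $\Cl(Y)$ to the group of numerical classes on $S$ has kernel of order at most $q^C$. Now use Lemma~\ref{lem:surface}(1).
\end{proof}

\subsection{Effective divisors and prime divisors}
We return to an arbitrary $Y\in\YY_e$. Write
\[
\chi(\alpha+mH)=\frac{e}{d!}m^d+\beta(\alpha)m^l+\gamma(\alpha)m^{l-1}+\cdots .
\]
By Lemma~\ref{lem:upper}(1),
\begin{equation}\label{eq:beta}
\beta(\alpha)=\beta_Y+\frac{\deg\alpha}{l!},\qquad|\beta_Y|\le C .
\end{equation}
Applying Lemma~\ref{lem:upper}(2) to $\alpha+mH$ and letting $m\to\infty$, we obtain
\begin{equation}\label{eq:gamma}
\gamma(\alpha)\le C-c\|\alpha\|^2\qquad\text{if $|\deg\alpha|$ is bounded.}
\end{equation}
For $l=1$, note that $\beta(\alpha)$ determines $P_\alpha$ and that $\gamma(\alpha)=\chi(\alpha)$.

For $\lambda\ge c$ and $R\ge0$, Lemma~\ref{lem:bounded}(2) gives
\begin{equation}\label{eq:gauss}
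\sum_{\deg\alpha=k,\ \|\alpha\|\ge R}q^{-\lambda\|\alpha\|^2}
\le q^{-\lambda R^2/2}\sum_{\deg\alpha=k}2^{-c\|\alpha\|^2/2}\le q^{C-\lambda R^2/2}.
\end{equation}
Combining this with Lemma~\ref{lem:upper}(2), we have for $k\ge1$
\begin{equation}\label{eq:tail}
\sum_{\deg\alpha=k,\ \|\alpha\|\ge R}\bigl(q^{h^0(\alpha)}-1\bigr)\le q^{\Phi(k)+(C-cR^2)k^{l-1}},
\end{equation}
with constants independent of $R$ and $k$. The class $\alpha$ contains exactly $(q^{h^0(\alpha)}-1)/(q_Y-1)$ effective divisors. So the case $R=0$ shows that
\begin{equation}\label{eq:crude}
p_k(Y)\le n_k(Y)\le q^{\Phi(k)+Ck^{l-1}}\le q^{\sigma_ek^d+Ck^l}.
\end{equation}

\begin{Proposition}\label{prop:div}
Let $s\in\ZZ$, and let $P$ be an integer-valued polynomial with leading term $em^d/d!$ and $P(0)=0$. Assume that $P_\alpha\le P$ for all $\alpha\in\Cl(Y)$ of degree $s$. Then
\[
\Theta(Y,s,P)=\frac1{q_Y-1}\sum_{\deg\alpha=s,\ P_\alpha=P}q^{\chi(\alpha)}
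\]
converges, and it is a finite sum if $l\ge2$. Both $n_{s+me}(Y)$ and $p_{s+me}(Y)$ are of type $(P,\Theta(Y,s,P))$, with constants depending also on $s$, $P$ and $M$.
\end{Proposition}

\begin{proof}
If no class has degree $s$, then all these numbers vanish. So assume that there is such a class, and put $k=s+me$. Lemma~\ref{lem:upper}(1) gives $\Phi(k)\le P(m)+Cm^{l-1}$. By \eqref{eq:tail}, for $m\ge C$ the terms with $\|\alpha\|>R$ in
\[
(q_Y-1)\,n_k(Y)=\sum_{\deg\alpha=s}\bigl(q^{h^0(\alpha+mH)}-1\bigr)
\]
contribute at most $q^{P(m)+(C-cR^2)m^{l-1}}$.

Suppose that $l\ge2$. Fix a bounded $R$ such that $C-cR^2\le-M$ and such that $P_\alpha=P$ implies $\|\alpha\|\le R$; the latter is possible by \eqref{eq:gamma}. By Lemma~\ref{lem:bounded}(1), at most $q^C$ terms remain. For $m\ge C$ they equal $q^{\chi(\alpha)}q^{P_\alpha(m)}-1$, where $\chi(\alpha)$ and the coefficients of $P_\alpha$ are bounded. The assertion for $n_k(Y)$ follows from \ref{sub:type}.

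Suppose that $l=1$. All classes of degree $s$ have the same polynomial $P_\alpha=Q\le P$, whose coefficients are bounded. Take $R=\epsilon m$ with a small constant $\epsilon>0$. By Lemma~\ref{lem:surface}(3), applied to $\alpha+jH$ with $0\le j<b$, we have $h^0(\alpha+mH)=\chi(\alpha)+Q(m)$ for $\|\alpha\|\le R$ and $m\ge C$. There are at most $q^Cm^C$ such classes. By \eqref{eq:gamma} and \eqref{eq:gauss}, the sum $\sum_{\deg\alpha=s}q^{\chi(\alpha)}$ is at most $q^C$, and its part with $\|\alpha\|>R$ is at most $q^{C-cm^2}$. Therefore
\[
\Bigl|(q_Y-1)\,n_k(Y)-q^{Q(m)}\sum_{\deg\alpha=s}q^{\chi(\alpha)}\Bigr|\le q^{P(m)+C-cm^2},
\]
and we conclude again by \ref{sub:type}.

Finally, apply Lemma~\ref{lem:monoid} to $Y$, using \eqref{eq:crude}. Since $P(m)\ge\sigma_ek^d-Ck^l$, there is a bounded $J$ such that $p_k(Y)$ differs from $\sum_{j<J}\mu_jn_{k-j}(Y)$ by at most $q^{P(m)-Mm}$ for $m\ge C$. Let $1\le j<J$. As there is a class of degree $s$, \eqref{eq:beta} shows that every class $\alpha$ of degree $s-j$ has $P_\alpha<P$. So $n_{k-j}(Y)$ is of type $(P,0)$ by what we have proved. Since $\mu_0=1$, the assertion for $p_k(Y)$ follows.
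\end{proof}

\section{Cycles on a projective scheme}

\subsection{Reduction to divisors}
Let $W\subset\PP^N_{\FF_q}$ be a subvariety of dimension $w$ and of degree $v$ with respect to $\OO(1)$. Let $h_W(t)$ be the dimension of the part of degree $t$ of its homogeneous coordinate ring. For $t\ge1$ we have
\begin{equation}\label{eq:hilbert}
\sum_{j=0}^{\min(v-1,\,t)}\binom{t-j+w}{w}\le h_W(t)\le v\binom{t+w}{w}.
\end{equation}
The upper bound is Chardin's \cite{Ch}. The lower bound is due to Nesterenko and, in this generality, to Sombra \cite{So}.

\begin{Lemma}\label{lem:interpolation}
There is a constant $C_1$, depending only on $\kappa$, with the following property. For integers $D\ge1$ and $k\ge D^2$, at most $q^{C_1k^d/D^l}$ subvarieties $V\subset X$ of dimension $l$ and degree $k$ lie on no $d$-dimensional subvariety of $X$ of degree at most $D$.
\end{Lemma}

\begin{proof}
Put $t=\lceil C_0k/D\rceil$, with $C_0$ a large constant, and $u=a^lk\binom{t+l}{l}$. Then $h_V(t)\le u$. We claim that $h_W(t)>u$ for every subvariety $W$ with $V\subsetneq W\subset X$. If $\dim W\ge l+2$, then \eqref{eq:hilbert} and $t^2\ge C_0^2k$ give
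\[
h_W(t)\ge\binom{t+l+2}{l+2}\ge\frac{t^2}{(l+2)^2}\binom{t+l}{l}>u .
\]
If $\dim W=d$, then $W$ has degree greater than $D$. Since $t\ge2D$ and $Dt\ge C_0k$,
\[
h_W(t)\ge\frac{D(t/2)^d}{d!}>a^lk(2t)^l\ge u .
\]

For every subvariety $W$ with $h_W(t)>u$, fix a subspace $\Lambda_W$ of dimension $u+1$ in the part of degree $t$ of its coordinate ring. This choice is made independently of $V$. If $V\subsetneq W\subset X$, then some non-zero $f\in\Lambda_W$ vanishes on $V$. Hence $V$ lies on a component of $W\cap\{f=0\}$, of dimension $\dim W-1$.

Starting from a component of $X_{\rm red}$ which contains $V$, we reach $V$ after at most $N$ such steps. Each step involves at most $q^{u+1}$ choices of $f$ and, by B\'ezout's theorem, at most $Ct^N$ choices of a component. So the number of $V$ is at most $C(q^{u+1}Ct^N)^N\le q^{Cu}$. As $u\le Ck^d/D^l$, the lemma follows.
\end{proof}

\begin{Proposition}\label{prop:reduction}
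For every integer $D\ge0$ there is a constant $C$, depending on $D$, such that
\[
\Bigl|p_k(X)-\sum_{e\le D}\sum_{Y\in\YY_e}p_k(Y)\Bigr|\le q^{\sigma_{D+1}k^d+Ck^l}
\qquad(k\ge1).
\]
\end{Proposition}

\begin{proof}
Choose $D'>D$ with $C_1/D'^{\,l}\le\sigma_{D+1}$. The sets $\YY_e$ with $e\le D'$ have at most $q^C$ members in all. We may assume that $k$ is large, because for bounded $k$ the left side is at most $q^C$.

By B\'ezout's inequality, an $l$-dimensional subvariety of degree $k$ then lies on the image of at most one such $Y$. By \ref{sub:family}(a), those lying on the image of a given $Y$ correspond bijectively to the prime divisors of degree $k$ on $Y$. It remains to apply \eqref{eq:crude} for $D<e\le D'$, and Lemma~\ref{lem:interpolation} with $D'$.
\end{proof}

\subsection{Effective cycles}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Each pair $(Y,0)$ with $Y\in\YY_\delta$ is admissible, and each admissible pair has $\deg\alpha\le r$. By \eqref{eq:beta}, $\beta(\alpha)$ attains a maximum on the admissible pairs, and the pairs attaining it satisfy $0\le\deg\alpha\le r$. If $l=1$, this proves that $P$ exists. If $l\ge2$, then by \eqref{eq:gamma} and Lemma~\ref{lem:bounded} only finitely many of these pairs have $\gamma(\alpha)$ above a given number, so again $P$ exists.

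Suppose for a moment that $r=0$. Then $P$ is attained by a pair $(Y,\alpha)$ with $\deg\alpha=0$ and $\|\alpha\|$ bounded. Indeed, we may take $\alpha=0$ if $l=1$, while $\gamma(\alpha)\ge\gamma(0)\ge-C$ if $l\ge2$. By Lemma~\ref{lem:bounded}(1), $P$ belongs to a finite set depending only on $\kappa$, and $\theta_0\ge q^{-C}$.

Now let $r$ be arbitrary, and put $\sigma=\sigma_\delta$. Proposition~\ref{prop:reduction} with $D=\delta-1$ gives $p_k(X)\le q^{\sigma k^d+Ck^l}$, so Lemma~\ref{lem:monoid} applies to $X$. Combine it with Proposition~\ref{prop:reduction} for $D=\delta$. Since $\sigma_{\delta+1}<\sigma$, we find
\begin{equation}\label{eq:main}
\Bigl|n_k(X)-\sum_{Y\in\YY_\delta}\ \sum_{0\le j<J}n_j(X)\,p_{k-j}(Y)\Bigr|
\le q^{\sigma k^d-(\sigma J-C)k^l}
\end{equation}
when $k$ is large in terms of $J$ and $\kappa$. Here $C$ is independent of $J$.

Put $k=r+m\delta$. As $P(m)\ge\sigma k^d-Ck^l$, we can choose $J>r$, depending only on $\kappa,r,P,M$, so that the right side of \eqref{eq:main} is at most $q^{P(m)-Mm}$. If $n_j(X)>0$, every class of degree $r-j$ on $Y$ gives an admissible pair. Hence $p_{k-j}(Y)$ is of type $(P,\Theta(Y,r-j,P))$ by Proposition~\ref{prop:div}. It follows that $n_{r+m\delta}(X)$ is of type $(P,\theta)$, where
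\[
\theta=\sum_{Y\in\YY_\delta}\ \sum_{0\le j<J}n_j(X)\,\Theta(Y,r-j,P).
\]
This equals $\theta_0$, because admissible pairs with $P_\alpha=P$ have $0\le\deg\alpha\le r$. The coefficients of an asymptotic expansion are unique, so the $\theta_i$ do not depend on $M$. This proves (2), and (1) is the case $M=1$.
\end{proof}

\begin{Remark}
The terms with $j>r$ in \eqref{eq:main} are of type $(P,0)$. Therefore, apart from a proportion $O(q^{-m})$, every effective cycle of degree $r+m\delta$ is the sum of an effective cycle of degree at most $r$ and the image of one prime divisor on a member of $\YY_\delta$.
\end{Remark}

\subsection{Subvarieties}
In this subsection constants may depend on all the data. For $Y\in\YY_e$, let $\iota(Y)$ be the positive generator of $\deg\Cl(Y)$. It divides $e$, which is the degree of the class $H$. We need a Bertini theorem with prescribed base locus. It is related to the results of Charles and Poonen \cite{ChP}, and here it follows by counting.

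\begin{Lemma}\label{lem:bertini}
Let $W\subset X$ be a subvariety of dimension $w\ge d$. Let $V_1,\dots,V_v$ be distinct $l$-dimensional subvarieties of $W$ at whose generic points $W$ is regular. Then $W$ has a $d$-dimensional subvariety which contains all the $V_i$ and is regular at their generic points.
\end{Lemma}

\begin{proof}
By induction it suffices, for $w\ge l+2$, to find such a subvariety of dimension $w-1$. We work on the normalization $W'$ of $W$, which is isomorphic to $W$ near the generic points of the $V_i$. Let $I_i$ be the ideal sheaf of the lift of $V_i$, and let $\mathfrak m_i$ be the maximal ideal at its generic point.

For large $t$, global generation provides a section $f_i$ of $I_i\prod_{j\ne i}I_j^2\otimes H^{\otimes t}$ which is not in $\mathfrak m_i^2$. Every element of
\[
f_1+\cdots+f_v+H^0\Bigl(W',\prod_jI_j^2\otimes H^{\otimes t}\Bigr)
\]
lies in $\mathfrak m_i\setminus\mathfrak m_i^2$ for all $i$. So its divisor contains the lifts of the $V_i$ and is regular at their generic points. We obtain at least $q^{h^0(W',tH)-Ct^l}$ such divisors, of degree $k=t\deg W$.

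Now use Section~\ref{sec:div} and Lemma~\ref{lem:monoid} for $W'$, with $w-1$ in place of $l$. We have $\Phi(k)=h^0(W',tH)+O(t^{w-2})$, and $\Phi(k-j)\le\Phi(k)-ct^{w-1}$ for fixed $j\ge1$ and large $t$. By \eqref{eq:crude} and the first estimate of Lemma~\ref{lem:monoid} with a large $J$, at most $q^{h^0(W',tH)-ct^{w-1}}$ effective divisors of degree $k$ fail to be prime. As $w-1>l$, one of our divisors is prime when $t$ is large. Its image in $W$ is the required subvariety.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Write $X_{\rm red}$ as a finite disjoint union of regular integral locally closed subschemes $U$. If $\dim U\ge d$, let $\iota(U)$ be the greatest common divisor of the degrees of the $l$-dimensional subvarieties whose generic point lies in $U$. Finitely many of them already have this greatest common divisor. Applying Lemma~\ref{lem:bertini} to these and to $W=\overline U$, and normalizing, we obtain $Y_U\in\bigcup_e\YY_e$ with $\iota(Y_U)\mid\iota(U)$.

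Conversely, suppose that the generic point of some $Y\in\YY_e$ maps into $U$. Only finitely many prime divisors of $Y$ map into $\overline U\setminus U$. By weak approximation for discrete valuations, every divisor class has a representative in which none of them occurs. Pushing it forward to $X$, we see that $\iota(U)\mid\iota(Y)$.

Since $\delta(k)=\inf\{\deg Y\mid\iota(Y)\text{ divides }k\}$, all finite values of $\delta(k)$ are at most $D=\max_U\deg Y_U$. As $\iota(Y)$ divides $\deg Y$, the function $\delta(k)$ has period $D!$.

If $\delta(k)=\infty$, then no $\iota(U)$ divides $k$. So an $l$-dimensional subvariety of degree $k$ must be the closure of an $l$-dimensional stratum. This proves (1).

Let $\delta(r)=e<\infty$. The existence of $Q$ follows from \eqref{eq:beta}, \eqref{eq:gamma} and Lemma~\ref{lem:bounded}, exactly as for $P$. If $k\equiv r\pmod T$, then $p_k(Y)=0$ whenever $\deg Y<e$. Hence (2) follows from Proposition~\ref{prop:reduction} with $D=e$ and from Proposition~\ref{prop:div}.
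\end{proof}

\section{Chow varieties and examples}

\subsection{The dimension of Chow varieties}
We regard $\Chow_{l,k}(X)$ as a closed subset of the projective space of Chow forms. For a family of projective schemes, these sets are the geometric fibers of a closed subset of a projective bundle over the base; see \cite[I.3]{Ko}. Over a finite field, the rational points of $\Chow_{l,k}(X)$ are the Galois invariant cycles, so their number is $n_k(X)$.

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Put $f(m)=\dim\Chow_{l,r+m\delta}(X)$, with $\dim\emptyset=-\infty$. Spread out $(X,H)$ and a projective embedding over an integral scheme of finite type over $\ZZ$. For each $i\ge r$, choose a closed point at which the Chow varieties of $l$-cycles of degree at most $i$, and of $d$-cycles of degree at most $\delta$, have the same dimensions as for $X$. Then make an extension of the residue field of sufficiently divisible degree. By the Lang--Weil estimates, we obtain polarized schemes $X_i$ over fields $\FF_{q_i}$, with $q_i\to\infty$, such that
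\[
\lim_{i\to\infty}\log_{q_i}n_{r+m\delta}(X_i)=f(m)\qquad\text{for each $m$.}
\]
They have bounded complexity and minimal degree $\delta$, and $n_r(X_i)>0$.

Specialization may create new divisor classes, so we must discard those which escape to infinity. Call a polynomial \emph{recurrent} if there is an $R$ such that, for infinitely many $i$, it equals $P_\alpha$ for an admissible pair on $X_i$ with $|\deg\alpha|\le R$ and $\|\alpha\|\le R$. For each $R$ only finitely many polynomials occur in this way, by Lemma~\ref{lem:bounded}(1). The pairs $(Y,0)$ show that recurrent polynomials exist, and that in looking for a largest one we may assume $0\le\deg\alpha\le r$. Then $\beta(\alpha)$ takes finitely many values. If $l\ge2$, a lower bound for $\gamma(\alpha)$ bounds $\|\alpha\|$, by \eqref{eq:gamma}. Hence there is a largest recurrent polynomial $P$. Pass to a subsequence along which it is realized with a fixed $R$.

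Choose $J$ as in the proof of Theorem~\ref{thm:A}, for this $P$ and $M=1$. Call an index $(Y,j)$ in \eqref{eq:main} for $X_i$ \emph{bad} if $n_j(X_i)>0$ and some class $\alpha$ of degree $r-j$ on $Y$ has $P_\alpha>P$. We claim that, for every $R'$ and all large $i$, no bad index has a class $\alpha'$ of degree $r-j$ with $\|\alpha'\|\le R'$. Indeed, given such an $\alpha'$, we can choose $\alpha$ of the same degree with $P_\alpha>P$ and with $\|\alpha\|$ bounded in terms of $R'$. For $l=1$, take $\alpha=\alpha'$. For $l\ge2$, arrange that $P_\alpha\ge P_{\alpha'}$ and use \eqref{eq:gamma}. If this happened for infinitely many $i$, some polynomial larger than $P$ would be recurrent. This proves the claim.

An effective class of degree $k$ has norm at most $Ck$. So, for fixed $m$ and large $i$, the bad terms of \eqref{eq:main} with $k=r+m\delta$ vanish. By Proposition~\ref{prop:div}, the sum of the other terms is of type $(P,\tau_i)$ for some $\tau_i\le q_i^C$, with constants independent of $i$. For large $i$, the claim shows that the index of the pair realizing $P$ is not bad, whence $\tau_i\ge q_i^{-C}$. Thus, for each $m\ge C$ and all $i$ large in terms of $m$,
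\[
\bigl|n_{r+m\delta}(X_i)\,q_i^{-P(m)}-\tau_i\bigr|\le q_i^{C-m}.
\]
For $m>2C$ we conclude that $f(m)-P(m)=\lim_i\log_{q_i}\tau_i$, which does not depend on $m$.
\end{proof}

\subsection{Remarks}\label{sub:remarks}
We end with three explicit cases.

\begin{Remark}
Let $X\subset\PP^4$ be a smooth quadric, $H=\OO(1)$ and $l=1$. Then $\delta=2$. The set $\YY_2$ consists of $q^2(q^2+1)/2$ split quadrics, $q^2(q^2-1)/2$ non-split quadrics, and $(q+1)(q^2+1)$ cones. Theorem~\ref{thm:A} gives
\begin{align*}
n_{2m}(X)&\sim\frac{q^{(m+1)^2}}{q-1}\Bigl(\frac{q^5-1}{q-1}+q^2(q^2+1)\sum_{j\ge1}q^{-j^2}\Bigr),\\
n_{2m+1}(X)&\sim\frac{q^{(m+1)(m+2)}}{q-1}\,(q^2+1)\Bigl(q+1+q^2\sum_{j\ge1}q^{-j(j-1)}\Bigr).
\end{align*}
The summand $q+1$ in the second line comes from non-Cartier divisors on the cones.
\end{Remark}

\begin{Remark}
Let $X=(\PP^1)^n$ with $n\ge d$ and $H=\OO(1,\dots,1)$. This is the case to which the upper bound is reduced in \cite{Mo}. The degree of a $d$-dimensional subvariety is $d!$ times the sum of the degrees of its projections to $(\PP^1)^d$. Hence $\delta=d!$, and the members of $\YY_\delta$ are obtained by giving rational values to $n-d$ coordinates. A divisor class of multidegree $(k_1,\dots,k_d)$ on one of them has degree $l!\sum k_i$ and $\chi=\prod(k_i+1)$. For $l\ge2$ and $0\le s<d$, we get
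\[
n_{l!(dm+s)}(X)\sim\binom nd\binom ds\frac{(q+1)^{n-d}}{q-1}\,q^{(m+2)^s(m+1)^{d-s}}.
\]
For $n=3$ and $l=2$, summing directly over multidegrees shows that
\[
n_{6m}(X)=\frac{q^{(m+1)^3}}{q-1}\bigl(1+6q^{-m-1}+O(q^{-2m})\bigr).
\]
So the error term in Theorem~\ref{thm:A}(1) is attained.
\end{Remark}

\begin{Remark}
Let $X=\PP^2\times\PP^1$, $H=\OO(2,3)$ and $l=1$. A surface of bidegree $(x,y)$ has degree $12x+4y$. Those of degree less than $12$ are fibers over closed points of $\PP^1$, and they carry only curves of even degree. The product of a line with $\PP^1$ has degree $12$ and carries curves of degrees $2$ and $3$. Thus $\delta(k)=4$ for even $k$ and $\delta(k)=12$ for odd $k$. By Theorem~\ref{thm:B}, $\log_qp_k(X)$ is asymptotic to $k^2/8$ for even $k$ and to $k^2/24$ for odd $k$, although $\log_qn_k(X)\sim k^2/8$ for both parities.
\end{Remark}

\begin{thebibliography}{99}

\bibitem{CGM} E. Cesaratto, J. von zur Gathen and G. Matera, \emph{The number of reducible space curves over a finite field}, J. Number Theory 133 (2013); arXiv:1307.1633.

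\bibitem{Ch} M. Chardin, \emph{Une majoration de la fonction de Hilbert et ses cons\'equences pour l'interpolation alg\'ebrique}, Bull. Soc. Math. France 117 (1989).

\bibitem{CP} M. Chardin and P. Philippon, \emph{R\'egularit\'e et interpolation}, J. Algebraic Geom. 8 (1999).

\bibitem{ChP} F. Charles and B. Poonen, \emph{Bertini irreducibility theorems over finite fields}, J. Amer. Math. Soc. 29 (2016).

\bibitem{EH} D. Eisenbud and J. Harris, \emph{The dimension of the Chow variety of curves}, Compositio Math. 83 (1992).

\bibitem{GLP} L. Gruson, R. Lazarsfeld and C. Peskine, \emph{On a theorem of Castelnuovo, and the equations defining space curves}, Invent. Math. 72 (1983).

\bibitem{Ha} C. D. Haessig, \emph{On the zeta function of divisors for projective varieties with higher rank divisor class group}, arXiv:0803.3355.

\bibitem{Ho} A. Holschbach, \emph{A Chebotarev-type density theorem for divisors on algebraic varieties}, arXiv:1006.2340.

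\bibitem{HL} D. Huybrechts and M. Lehn, \emph{The geometry of moduli spaces of sheaves}, 2nd ed., Cambridge Univ. Press, 2010.

\bibitem{Kl} S. Kleiman, \emph{Les th\'eor\`emes de finitude pour le foncteur de Picard}, SGA 6, Expos\'e XIII, Lecture Notes in Math. 225, Springer, 1971.

\bibitem{Ko} J. Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

\bibitem{KM} J. Koll\'ar and T. Matsusaka, \emph{Riemann--Roch type inequalities}, Amer. J. Math. 105 (1983).

\bibitem{La1} A. Langer, \emph{Semistable sheaves in positive characteristic}, Ann. of Math. 159 (2004).

\bibitem{La2} A. Langer, \emph{Intersection theory and Chern classes on normal varieties}, arXiv:2210.08766.

\bibitem{Le} B. Lehmann, \emph{Asymptotic behavior of the dimension of the Chow variety}, Adv. Math. 308 (2017); arXiv:1309.0880.

\bibitem{Mo} A. Moriwaki, \emph{The number of algebraic cycles with bounded degree}, arXiv:math/0209287.

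\bibitem{Mu1} D. Mumford, \emph{The topology of normal singularities of an algebraic surface and a criterion for simplicity}, Publ. Math. IH\'ES 9 (1961).

\bibitem{Mu2} D. Mumford, \emph{Lectures on curves on an algebraic surface}, Ann. of Math. Studies 59, Princeton Univ. Press, 1966.

\bibitem{So} M. Sombra, \emph{Bounds for the Hilbert function of polynomial ideals and for the degrees in the Nullstellensatz}, J. Pure Appl. Algebra 117/118 (1997); arXiv:alg-geom/9610006.

\bibitem{Wa} M. N. Walsh, \emph{The polynomial method over varieties}, Invent. Math. 222 (2020); arXiv:1811.07865.

\bibitem{Wan} D. Wan, \emph{Zeta functions of algebraic cycles over finite fields}, Manuscripta Math. 74 (1992).

\end{thebibliography}

\end{document}
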